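\documentclass[a4paper]{amsart}
\usepackage[a4paper,width={16cm},left=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Lip}{Lip}
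\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Eigenvalues with a disappearing Neumann region]{Eigenvalues of the Laplacian with a disappearing Neumann region: arbitrary shapes and optimal boundary regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the variation of the Dirichlet eigenvalues of the Laplacian when a Neumann condition is imposed on a small part of the boundary. We find the sharp asymptotics of every eigenbranch, uniformly in the shape of the Neumann region, at boundary points where a tangent plane or cone is approached at a Dini rate. The Dini condition is optimal. Without it, each branch either keeps a well-defined exponent or varies less than every power of the size of the region. The second case occurs: in every dimension $N\ge3$ we construct a $C^1$ domain whose second Dirichlet eigenfunction vanishes to infinite order at a boundary point. The construction also shows that strong unique continuation at the boundary fails for harmonic functions in $C^1$ domains.
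\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Dirichlet eigenvalues of the Laplacian in a bounded domain of $\R^N$, perturbed by switching to a Neumann condition on a small part of the boundary. If this part has size $\e$ and shrinks to a point, then under suitable assumptions the eigenvalue variation behaves like $C\e^{N+2\gamma-2}$, where $\gamma$ is the vanishing order of an eigenfunction at that point. Our aim is to find out which assumptions this law needs, and what happens when they fail.

In the plane, complete expansions go back to Gadyl'shin \cite{Ga}; see also \cite{AFL}. For $N\geq3$, Felli, Noris and Ognibene \cite{FNO} proved the law for a simple eigenvalue, a $C^{1,1}$ boundary, and Neumann regions cut out by the dilations of a strictly star-shaped $C^{1,1}$ set. For other sets they obtained upper and lower bounds. Abatangelo and Ognibene \cite{AO} removed star-shapedness and treated multiple eigenvalues, for dilations of a Lipschitz subset of a flat piece of the boundary. They also introduced the boundary torsional rigidity used below. Abstract expansions in terms of such quantities are developed in \cite{BS,BORS}. Related results are in \cite{HW} for waveguides and in \cite{BDV} for source problems.

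Let $\Omega\subset\R^N$, $N\ge2$, be a bounded connected Lipschitz open set. For a relatively open set $\Sigma\subset\partial\Omega$, of surface measure $|\Sigma|$, let $V_\Sigma$ be the closure in $H^1(\Omega)$ of the Lipschitz functions on $\overline\Omega$ whose support lies in $\Omega\cup\Sigma$. We denote by $\lambda_1(\Sigma)\le\lambda_2(\Sigma)\le\cdots$ the eigenvalues of
\[
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega\setminus\Sigma,\qquad \partial_\nu u=0\ \text{ on }\Sigma,
\]
understood weakly in $V_\Sigma$, and by $\lambda_k=\lambda_k(\emptyset)$ the Dirichlet eigenvalues. We fix an eigenvalue $\lambda=\lambda_n=\dots=\lambda_{n+m-1}$ of multiplicity $m$, with eigenspace $E$, and study the variations
\[
\delta_i(\Sigma):=\lambda-\lambda_{n+i-1}(\Sigma),\qquad i=1,\dots,m.
\]
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Eigenvalues of quadratic forms on subspaces of $E$ refer to this norm and are listed in nonincreasing order.

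For $\varphi\in E$, the boundary torsional rigidity is
\[
\cT_\Sigma(\varphi):=\sup_{v\in V_\Sigma}\big\{2L_\varphi(v)-\|\nabla v\|^2\big\},\qquad L_\varphi(v):=\int_\Omega(\nabla\varphi\cdot\nabla v-\lambda\varphi v)\,dx .
\]
For $|\Sigma|$ small this is a quadratic form on $E$, whose eigenvalues we call $\tau_i(\Sigma)$. Let $\kappa(\Sigma)$ be the supremum of $\|w\|^2/\|\nabla w\|^2$ over the nonzero harmonic functions $w\in V_\Sigma$. Our first result compares $\delta_i$ with $\tau_i$ for arbitrary Neumann regions. The error is relative to each single branch, whereas in the corresponding statement of \cite{AO} it is measured by the largest one.

\begin{theorem}\label{t:comparison}
We have $\sup_{|\Sigma|\le t}\kappa(\Sigma)\to0$ as $t\to0$. There are $c,C>0$, depending only on $\Omega$ and $\lambda$, such that, if $0<|\Sigma|\le c$, then
\[
\tau_i(\Sigma)>0\quad\text{and}\quad|\delta_i(\Sigma)-\tau_i(\Sigma)|\le C\kappa(\Sigma)\,\tau_i(\Sigma),\qquad i=1,\dots,m.
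\]
\end{theorem}

We now let the Neumann region shrink to $0\in\partial\Omega$. We write $x=(x',x_N)$, and $B_r$, $B_r'$ for the balls centred at the origin in $\R^N$, $\R^{N-1}$. Near $0$ we have $\Omega=\{x_N>g(x')\}$, with $g$ Lipschitz and $g(0)=0$. We assume that, for some positively $1$-homogeneous Lipschitz function $g_0$,
\begin{equation}\label{e:cone}
\omega(r):=\|\nabla(g-g_0)\|_{L^\infty(B_r')}\to0\quad\text{as }r\to0 .
\end{equation}
The tangent cone is $\Gamma:=\{x_N>g_0(x')\}$, and $\Gamma_r:=\Gamma\cap B_r$. Every point of a $C^1$ boundary satisfies \eqref{e:cone} with $g_0=0$, in suitable coordinates; edges and vertices are allowed too. We fix $R_0>0$ and a nonempty open set $S_*\subset B'_{R_0}$, and consider
\begin{equation}\label{e:family}
\Sigma_\e:=\{(x',g(x')):x'\in\e S_\e\},\qquad S_\e\text{ open},\quad S_*\subset S_\e\subset B'_{R_0}.
\end{equation}
The sets $S_\e$ need not be regular and need not converge. All the limits below are uniform with respect to their choice.

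Let $\cP_\gamma$ be the space of $\gamma$-homogeneous harmonic functions in $\Gamma$, with $\gamma>0$, that vanish on $\partial\Gamma$. The set $\Deg\Gamma$ of those $\gamma$ for which $\cP_\gamma\ne\{0\}$ is discrete; for a half-space it is $\{1,2,\dots\}$. For a bounded open set $S\subset\R^{N-1}$, let $X(S)$ be the space of Lipschitz functions on $\overline\Gamma$ whose support is a compact subset of $\Gamma\cup\{(x',g_0(x')):x'\in S\}$. For a finite sum $\psi$ of elements of the spaces $\cP_\gamma$ we set
\[
\cC(S,\psi):=\sup_{v\in X(S)}\int_\Gamma\big(2\nabla\psi\cdot\nabla v-|\nabla v|^2\big)\,dx .
\]
If $\Gamma$ is a half-space and $\psi$ is homogeneous, this is the coefficient found in \cite{FNO}.

The map $F(y):=(y',y_N+g(y')-g_0(y'))$ sends $\Gamma$ onto $\Omega$ near $0$. For $\varphi\in E$ we put
\[
u_r(y):=\varphi(F(ry)),\qquad M_\varphi(r):=\|u_r\|_{L^2(\Gamma_1)},\qquad \gamma(\varphi):=\lim_{r\to0}\frac{\log M_\varphi(r)}{\log r}.
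\]
By Lemma \ref{l:order}, the vanishing order $\gamma(\varphi)$ exists in $\Deg\Gamma\cup\{\infty\}$ for $\varphi\neq0$; we set $\gamma(0)=\infty$. The sets $\{\varphi:\gamma(\varphi)\ge k\}$ are subspaces of $E$. As in \cite{ALM,AO}, they determine an orthogonal decomposition
\[
E=E_1\oplus\dots\oplus E_\ell,\qquad k_1<\dots<k_\ell\le\infty,
\]
in which the nonzero elements of $E_j$ have order $k_j$. Let $\gamma_1\le\dots\le\gamma_m$ be the numbers $k_j$, each repeated $\dim E_j$ times, and let $E_\fin$ be the sum of the spaces $E_j$ with $k_j<\infty$. Let $\cP$ be the sum of the spaces $\cP_\gamma$ with $\gamma$ at most the largest finite $k_j$, and let $\Pi_r\varphi$ be the projection of $u_r$ onto $\cP$ in $L^2(\Gamma_1)$.

\begin{theorem}\label{t:exponent}
Assume \eqref{e:cone} and \eqref{e:family}, and let $\mu_i^\e$ be the eigenvalues of the form $\varphi\mapsto\cC(S_\e,\Pi_\e\varphi)$ on $E_\fin$. The following holds as $\e\to0$.
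\begin{enumerate}[\rm(i)]
\item If $\gamma_i<\infty$, then $\delta_i(\Sigma_\e)=(1+o(1))\,\e^{N-2}\mu_i^\e=\e^{N+2\gamma_i-2+o(1)}$.
\item If $\gamma_i=\infty$, then $0<\delta_i(\Sigma_\e)=O(\e^k)$ for every $k$.
\end{enumerate}
\end{theorem}

We obtain exact powers under the Dini condition
\begin{equation}\label{e:dini}
\int_0\frac{\omega(r)}r\,dr<\infty .
\end{equation}
In this case all the orders are finite, and for $\varphi\in E_j$ the limit $\Psi\varphi:=\lim_{r\to0}r^{-k_j}u_r\in\cP_{k_j}$ exists (Proposition \ref{p:dini}). We extend $\Psi$ linearly to $E$. For the indices $i$ with $\gamma_i=k_j$, we define $\cC_i(S)$ to be the eigenvalues of the form
\begin{equation}\label{e:schur}
E_j\ni\varphi\longmapsto\min_{\chi\in E_1\oplus\dots\oplus E_{j-1}}\cC(S,\Psi\varphi+\Psi\chi).
\end{equation}
For a simple eigenvalue with normalized eigenfunction $\varphi$, this gives $\cC_1(S)=\cC(S,\Psi\varphi)$.

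\begin{theorem}\label{t:main}
Assume \eqref{e:cone}, \eqref{e:family} and \eqref{e:dini}. Then, for $i=1,\dots,m$, the order $\gamma_i$ is finite, $\cC_i(S_\e)$ lies between two positive constants, and
\[
\lambda_{n+i-1}(\Sigma_\e)=\lambda-\cC_i(S_\e)\,\e^{N+2\gamma_i-2}+o(\e^{N+2\gamma_i-2})\quad\text{as }\e\to0 .
\]
\end{theorem}

One may take $S_\e=S$ for any nonempty bounded open set $S$. For the regions considered in \cite{FNO} we get the following result, which contains Theorems 1.1 and 1.2 of that paper.

\begin{corollary}\label{c:V}
Assume \eqref{e:cone} and \eqref{e:dini}. Let $\cV\ni0$ be a bounded open subset of $\R^N$, and set $S=\{x':(x',g_0(x'))\in\cV\}$ and $K=\{x':(x',g_0(x'))\in\overline\cV\}$. For every bounded open set $S'\supset K$,
\[
\cC_i(S)\le\liminf_{\e\to0}\frac{\delta_i(\e\cV\cap\partial\Omega)}{\e^{N+2\gamma_i-2}}\le\limsup_{\e\to0}\frac{\delta_i(\e\cV\cap\partial\Omega)}{\e^{N+2\gamma_i-2}}\le\cC_i(S').
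\]
The limit exists and equals $\cC_i(S)$ if $g=g_0$ near $0$, or if $\overline\cV\subset t\cV$ for all $t>1$.
\end{corollary}

\begin{remark}
The formula for multiple eigenvalues in the arXiv version of \cite{AO}, stated there first for thin tubes, uses the restriction of the limit form to $E_j$, without the minimum in \eqref{e:schur}. The two agree if $j=1$ or if the cross terms vanish, but not in general. Take $\Omega=(-\frac\pi2,\frac\pi2)\times(0,\pi)$ and $\lambda=5$, so that $\Psi E_1=\R x_2$ and $\Psi E_2=\R x_1x_2$. With $I=(-1,1)$ and $S=a+I$ we have $\cC(S,x_1x_2)=\cC(I,x_1x_2)+a^2\cC(I,x_2)$, while \eqref{e:schur} does not depend on $a$. For perforated domains, see the corrigendum to \cite{ALM}.
\end{remark}

It is natural to ask whether a power law holds in every $C^1$ domain. The next two theorems show that it does not. The first says that \eqref{e:dini} cannot be replaced by any weaker modulus of continuity. It reflects the known failure of Hopf's lemma in non-Dini domains, see \cite{AN}.

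\begin{theorem}\label{t:nondini}
Let $\omega_0$ be continuous, increasing and concave on $[0,1]$, with $\omega_0(0)=0$ and $\int_0^1\omega_0(r)\,dr/r=\infty$. For every $N\ge2$ there is a domain $\Omega$ such that $\nabla g(0)=0$, $\nabla g$ has modulus of continuity $O(\omega_0)$, and every family \eqref{e:family} satisfies
\[
\lambda_1-\lambda_1(\Sigma_\e)=\e^{N+o(1)},\qquad\liminf_{\e\to0}\e^{-N}\big(\lambda_1-\lambda_1(\Sigma_\e)\big)=0 .
\]
\end{theorem}

The second shows that case (ii) of Theorem \ref{t:exponent} occurs.

\begin{theorem}\label{t:flat}
Let $N\ge3$.
\begin{enumerate}[\rm(i)]
\item There is a bounded $C^1$ domain $\Omega\subset\R^N$, smooth away from $0\in\partial\Omega$, such that $\lambda_2$ is simple and its eigenfunction is $O(|x|^k)$ as $x\to0$, for every $k$. Consequently every family \eqref{e:family} satisfies
\[
0<\lambda_2-\lambda_2(\Sigma_\e)=O(\e^k)\quad\text{for every }k.
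\]
\item There are a domain $\Omega$ with the same regularity and a nonzero harmonic function in $\Omega\cap B_{1/2}$ which vanishes continuously on $\partial\Omega\cap B_{1/2}$ and is $O(|x|^k)$ for every $k$.
\end{enumerate}
\end{theorem}

Harmonic functions that vanish on an open piece of the boundary have finite vanishing order there if the domain is convex or $C^{1,\mathrm{Dini}}$ \cite{AEK,AE,KN}. To our knowledge the question was open for $C^1$ and for Lipschitz domains. The dichotomy of Kriventsov and Li \cite{KL} leaves infinite order as a possibility, and Logunov, Malinnikova, Nadirashvili and Nazarov \cite[Section 3.2]{LMNN} leave open whether the doubling index at the boundary of a Lipschitz domain stays bounded. Theorem \ref{t:flat}(ii) shows that it need not, even in the class $C^1$. It concerns a single point, so it has no bearing on the conjecture about boundary critical sets of positive measure, which Tolsa \cite{To} proved for $C^1$ domains.

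\begin{remark}\label{r:optimal}
Neither the index $2$ nor the dimension $3$ can be lowered in Theorem \ref{t:flat}(i). The first eigenfunction is positive, so a Harnack chain bounds it below by a power of $t$ at the points $te_N$. If $N=2$, flattening the boundary and reflecting oddly gives a planar equation in divergence form with bounded coefficients. Such equations have the strong unique continuation property \cite{Al}.
\end{remark}

Theorem \ref{t:comparison} follows from a count of the negative directions of a quadratic form. It reduces the problem to the study of the unperturbed eigenfunctions, so that no monotonicity formula for the mixed problem is needed. For their vanishing orders we adapt the compactness argument of \cite{LS,KL} and the change of centre of \cite{KN,LMNN}; expansions of harmonic functions in Dini domains are due to Kenig and Zhao \cite{KZ}. To prove Theorem \ref{t:flat} we raise the vanishing order one unit at a time, by passing through wedges in which two degrees of homogeneity cross. Switching between crossing modes is the idea behind the examples of Pli\'s and Miller \cite{Pl,Mi} for equations with H\"older coefficients. Here the operator is fixed, and the switch is produced by perturbing the boundary.

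In Section \ref{s:comparison} we prove Theorem \ref{t:comparison}. Section \ref{s:orders} studies vanishing orders and Section \ref{s:blowup} the blow-up of the torsional rigidity. Section \ref{s:proofs} combines them to prove Theorems \ref{t:exponent} and \ref{t:main} and Corollary \ref{c:V}. Theorems \ref{t:nondini} and \ref{t:flat} are proved in Sections \ref{s:nondini} and \ref{s:flat}. The appendix contains a lemma on quadratic forms.

\section{Comparison with the torsional rigidity}\label{s:comparison}

\begin{proof}[Proof of Theorem \ref{t:comparison}]
The trace maps $H^1(\Omega)$ into $L^q(\partial\Omega)$ for some $q>2$. Hence
\[
\|w\|_{L^2(\partial\Omega)}\le C|\Sigma|^{\frac12-\frac1q}\|w\|_{H^1(\Omega)}\quad\text{for }w\in V_\Sigma .
\]
Since $\|w\|_{H^1(\Omega)}\le C(\|\nabla w\|+\|w\|_{L^2(\partial\Omega)})$, the norm $\|\nabla w\|$ is uniformly equivalent to the $H^1$ norm on $V_\Sigma$ for $|\Sigma|$ small. Suppose that $|\Sigma_l|\to0$ and that $w_l\in V_{\Sigma_l}$ are harmonic with $\|\nabla w_l\|=1$. Every weak limit of $w_l$ is harmonic with zero trace, so $\|w_l\|\to0$. This proves the first assertion.

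The space $W$ of harmonic functions in $V_\Sigma$ is the orthogonal complement of $H^1_0(\Omega)$ for the Dirichlet product. Since $L_\varphi$ vanishes on $H^1_0(\Omega)$, it is represented by some $w_\varphi\in W$, and $\cT_\Sigma(\varphi)=\|\nabla w_\varphi\|^2$. Writing $(\cdot,\cdot)$ for the $L^2$ product, we have
\begin{equation}\label{e:riesz}
(\nabla w_\varphi,\nabla w)=L_\varphi(w)=-\lambda(\varphi,w)\quad\text{for }w\in W .
\end{equation}
In particular $\tau_1\le\lambda^2\kappa$, where $\kappa=\kappa(\Sigma)$. If $\cT_\Sigma(\varphi)=0$, the extension of $\varphi$ by zero solves $-\Delta\varphi=\lambda\varphi$ in a ball centred on $\Sigma$. It vanishes on an open subset of this ball, so $\varphi=0$ by analyticity. Thus $\tau_m>0$.

Let $3\beta$ be the distance from $\lambda$ to the set formed by $0$ and the other Dirichlet eigenvalues. For $0<t\le\beta$ put $\mu=\lambda-t$ and $q(u)=\|\nabla u\|^2-\mu\|u\|^2$ on $V_\Sigma$. Then $\delta_i>t$ if and only if $q$ has negative index at least $n+i-1$. Write $u=\varphi+z+w$, with $\varphi\in E$, $z\in H^1_0(\Omega)\cap E^\perp$ and $w\in W$. By \eqref{e:riesz},
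\[
q(u)=q(z)+t\|\varphi\|^2+\tfrac{2\mu}\lambda(\nabla w_\varphi,\nabla w)+\|\nabla w\|^2-\mu\|w\|^2-2\mu(z,w).
\]
With $C_0=\lambda+\lambda^2/\beta$, the last two terms are bounded in absolute value by $\beta\|z\|^2+C_0\kappa\|\nabla w\|^2$. Therefore $q^-\le q\le q^+$, where
\[
q^\pm(u)=q(z)\pm\beta\|z\|^2+t\|\varphi\|^2+\tfrac{2\mu}\lambda(\nabla w_\varphi,\nabla w)+(1\pm C_0\kappa)\|\nabla w\|^2 .
\]
The part involving $z$ has index $n-1$. Completing the square in $w$, for $C_0\kappa<1$, we find that $q^\pm$ has index
\[
n-1+\#\big\{i:(1-t/\lambda)^2\tau_i>(1\pm C_0\kappa)t\big\}.
\]
Hence, for $0<t\le\beta$,
\[
(1-t/\lambda)^2\tau_i>(1+C_0\kappa)t\ \Longrightarrow\ \delta_i>t\ \Longrightarrow\ \tau_i>(1-C_0\kappa)t .
\]
Recall that $\tau_i\le\lambda^2\kappa$. For $\kappa$ small, the choice $t=\tau_i/(1-C_0\kappa)$ gives $\delta_i\le t$, and the choice $t=(1-(C_0+3\lambda)\kappa)\tau_i$ gives $\delta_i>t$.
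\end{proof}

\section{Vanishing orders and limit profiles}\label{s:orders}

In Sections \ref{s:orders}--\ref{s:proofs} we assume \eqref{e:cone}, and we set $\bar\omega(r)=\omega(r)+r^2$.

\subsection{An equivalent problem on the tangent cone}
The map $F$ is bi-Lipschitz and preserves volume. Hence there is $r_1>0$ such that $u_r$ vanishes on $\partial\Gamma\cap B_{r_1/r}$ and
\begin{equation}\label{e:scaled}
-\dive(A(ry)\nabla u_r)=\lambda r^2u_r\quad\text{in }\Gamma_{r_1/r},\qquad\|A-I\|_{L^\infty(\Gamma_r)}\le C\omega(r),
\end{equation}
where $A=(DF)^{-1}(DF)^{-T}$. By analyticity, $\varphi\mapsto M_\varphi(r)$ is a norm on $E$. We write $M(r)$ when $\varphi$ is clear, and we note that $r^{N/2}M(r)$ is nondecreasing.

By separation of variables, a harmonic function $h\in H^1(\Gamma_R)$ that vanishes on $\partial\Gamma$ is a series $\sum_\gamma h_\gamma$ with $h_\gamma\in\cP_\gamma$, orthogonal in every $L^2(\Gamma_t)$, $t\le R$. In particular
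\begin{equation}\label{e:Mh}
M_h(t)^2:=\|h(t\,\cdot)\|^2_{L^2(\Gamma_1)}=\sum_{\gamma\in\Deg\Gamma}b_\gamma t^{2\gamma},\qquad b_\gamma=\|h_\gamma\|_{L^2(\Gamma_1)}^2 .
\end{equation}

\begin{lemma}\label{l:compact}
\begin{enumerate}[\rm(i)]
\item For $r$ small and $\varphi\in E$ we have $\|u_r\|_{H^1(\Gamma_{3/4})}\le CM(r)$. The harmonic function $h\in u_r+H^1_0(\Gamma_{3/4})$ satisfies $\|u_r-h\|_{H^1(\Gamma_{3/4})}\le C\bar\omega(r)M(r)$.
\item Let $r_l\to0$ and $\varphi_l\in E$. If the corresponding functions $u_{r_l}$ are bounded in $L^2(\Gamma_R)$, a subsequence converges in $H^1(\Gamma_{R'})$, for every $R'<R$, to a harmonic function vanishing on $\partial\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is Caccioppoli's inequality. The second follows by testing \eqref{e:scaled} and $\Delta h=0$ with $u_r-h$. In (ii), a subsequence converges weakly in $H^1(\Gamma_{R'})$ and strongly in $L^2(\Gamma_{R'})$ to a harmonic function $h$. Caccioppoli's inequality for $u_{r_l}-h$ makes the convergence strong.
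\end{proof}

\subsection{The doubling index}
For $\varphi\ne0$ let $\cN_\varphi(r)=\log_2(M(r)/M(r/2))\ge-N/2$. The next lemma is the analogue for eigenfunctions of the dichotomy in \cite{KL}.

\begin{lemma}\label{l:order}
For every $\sigma\in\R\setminus\Deg\Gamma$ there is $r_\sigma>0$ such that, for all $\varphi\in E\setminus\{0\}$ and $r\le r_\sigma$,
\begin{equation}\label{e:trap}
\cN_\varphi(r)\le\sigma\ \Longrightarrow\ \cN_\varphi(r/2)<\sigma .
\end{equation}
The order $\gamma=\gamma(\varphi)$ exists in $\Deg\Gamma\cup\{\infty\}$ and equals $\lim_l\cN_\varphi(2^{-l})$. If $\gamma<\infty$, the distance in $H^1(\Gamma_R)$ from $u_r/M(r)$ to $\cP_\gamma$ tends to $0$ as $r\to0$, for every $R$.
\end{lemma}

\begin{proof}
Suppose that \eqref{e:trap} fails for some $r_l\to0$ and $\varphi_l$, normalized by $M_{\varphi_l}(r_l/2)=1$. Lemma \ref{l:compact} gives a harmonic limit $h$ with $M_h(1)\le2^\sigma$, $M_h(1/2)=1$ and $M_h(1/4)\le2^{-\sigma}$. By \eqref{e:Mh},
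\[
0\ge4^{-\sigma}M_h(1)^2+4^\sigma M_h(1/4)^2-2M_h(1/2)^2=\sum_\gamma b_\gamma\big(2^{-\sigma}-2^{\sigma-2\gamma}\big)^2>0,
\]
a contradiction.

By \eqref{e:trap}, no $\sigma\notin\Deg\Gamma$ lies strictly between the lower and upper limits of $\cN_\varphi(2^{-l})$. So this sequence has a limit $\gamma\le\infty$. Summing over $l$ and using the monotonicity of $r^{N/2}M(r)$, we get $\log M(r)/\log r\to\gamma$. If $\gamma<\infty$, the functions $u_{2^{-l}}/M(2^{-l})$ are bounded in every $L^2(\Gamma_R)$. Each of their limits $h$ satisfies $M_h(2^j)=2^{j\gamma}$ for all $j\in\mathbb Z$, so $h\in\cP_\gamma\setminus\{0\}$ by \eqref{e:Mh}. A general radius $r$ reduces to a dyadic one by a dilation with factor in $[1,2]$.
\end{proof}

Multiple eigenvalues require estimates that are uniform on subspaces. We write $E_{\le j}=E_1\oplus\dots\oplus E_j$ and $E_{\ge j}=E_j\oplus\dots\oplus E_\ell$.

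\begin{lemma}\label{l:uniform}
The following holds for $r$ small, with constants independent of $\varphi$.
\begin{enumerate}[\rm(i)]
\item If $\sigma<k_j$, then $M_\varphi(r)\le C_\sigma r^\sigma\|\varphi\|$ for $\varphi\in E_{\ge j}$.
\item If $k_j<\sigma<\infty$, then $M_\varphi(r)\ge c_\sigma r^\sigma\|\varphi\|$ for $\varphi\in E_{\le j}$.
\item For every $R$, $\|u_r-\Pi_r\varphi\|_{H^1(\Gamma_R)}=o(M_\varphi(r))$ as $r\to0$, uniformly for $\varphi\in E_\fin$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check (i) on a basis. For (ii) we may assume that $(k_j,\sigma]$ does not meet $\Deg\Gamma$. Each unit vector $\varphi\in E_{\le j}$ has order at most $k_j$, so $\cN_\varphi(r)<\sigma$ for some dyadic $r\le r_\sigma$. This inequality persists for nearby $\varphi$ by continuity, and for all smaller dyadic radii by \eqref{e:trap}. By compactness of the unit sphere there is $r_*>0$ such that it holds for all dyadic $r\le r_*$ and all nonzero $\varphi\in E_{\le j}$. Hence
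\begin{equation}\label{e:growth}
M_\varphi(Rr)\le CR^\sigma M_\varphi(r)\quad\text{for }R\ge1,\ Rr\le r_*,\ \varphi\in E_{\le j}.
\end{equation}
Taking $Rr=r_*$ gives (ii).

Now let $E_{\le j}=E_\fin$, $r_l\to0$ and $\varphi_l\in E_\fin$ with $M_{\varphi_l}(r_l)=1$. By \eqref{e:growth} and Lemma \ref{l:compact}, a subsequence of $u_{r_l}$ converges in every $H^1(\Gamma_R)$ to a harmonic function $h$ with $M_h(R)\le CR^\sigma$ for $R\geq1$. By \eqref{e:Mh} we have $h\in\cP$. Thus $\Pi_{r_l}\varphi_l\to h$ as well, and (iii) follows.
\end{proof}

\subsection{The Dini case}
We use the following result of Kukavica and Nystr\"om \cite{KN}, in the form recalled in \cite[Section 3.2]{LMNN}. Let $h\not\equiv0$ be harmonic in a domain $D$ and continuous in $\overline D$, and let $z\in D$. Suppose that $\partial D$ is smooth and $h=0$ on $\partial D$ in a neighbourhood of $\overline{B_r(z)}$, and that $D\cap B_r(z)$ is star-shaped with respect to $z$. Then $\log\int_{D\cap B_\rho(z)}h^2$ is a convex function of $\log\rho$ for $\rho<r$.

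\begin{proposition}\label{p:dini}
Assume \eqref{e:dini}. Then every $\varphi\in E\setminus\{0\}$ has finite order $\gamma$, and $r^{-\gamma}u_r$ converges in every $H^1(\Gamma_R)$ to a nonzero element of $\cP_\gamma$.
\end{proposition}

\begin{proof}
The function $h(x,t)=\varphi(x)e^{\sqrt\lambda t}$ is harmonic in $D=\Omega\times\R$. Let $I(z,\rho)$ be the integral of $h^2$ over $D\cap B_\rho(z)$. For $r$ small set $b=3r\bar\omega(2r)$ and $z=(be_N,0)$. Since $x'\cdot\nabla g_0=g_0$, we have
\[
b+x'\cdot\nabla g(x')-g(x')\ge b/6>0\quad\text{for a.e. }|x'|<5r/4 .
\]
This inequality makes $D\cap B_r(z)$ star-shaped with respect to $z$. It remains strict when $g$ is replaced by a close mollification lying above $g$. On the resulting smooth domains, $h$ is uniformly approximated by the harmonic functions with boundary values $\operatorname{sgn}(h)(|h|-\epsilon)^+$, where $\epsilon$ is the maximum of $|h|$ on the mollified graph (as in \cite[Section 3.2]{LMNN}). So $\log I(z,\rho)$ is convex in $\log\rho$ for $\rho<r$, and
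\[
\log\frac{I(0,r/2)}{I(0,r/4)}\le\log\frac{I(z,r/2+b)}{I(z,r/4-b)}\le\Big(1+\frac{Cb}r\Big)\log\frac{I(z,r-b)}{I(z,r/2+b)}\le\big(1+C\bar\omega(2r)\big)\log\frac{I(0,r)}{I(0,r/2)} .
\]
Since $\sum_l\bar\omega(2^{-l})<\infty$, the ratios $I(0,2^{-l})/I(0,2^{-l-1})$ are bounded. Hence $I(0,r)$ is bounded below by a power of $r$, and $\gamma<\infty$.

Let $\psi(r)$ be the projection of $r^{-\gamma}u_r$ onto $\cP_\gamma$ in $L^2(\Gamma_1)$, and let $|\cdot|$ be the norm of this space. By Lemma \ref{l:order}, $|\psi(r)|=(1+o(1))r^{-\gamma}M(r)$ and $M(2r)\le CM(r)$. Apply Lemma \ref{l:compact}(i) to $u_{2r}$, and call $h$ the harmonic function it provides. For $s\in[r/2,r]$ we obtain $\psi(s)=(2r)^{-\gamma}h_\gamma+O(\bar\omega(2r)r^{-\gamma}M(r))$. Therefore
\[
|\psi(s)-\psi(r)|\le C\bar\omega(2r)\,|\psi(r)|\quad\text{for }s\in[r/2,r].
\]
By summability, $|\psi(r)|$ stays between two positive constants and $\psi(r)$ converges as $r\to0$. The last assertion of Lemma \ref{l:order} completes the proof.
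\end{proof}

\section{Blow-up analysis}\label{s:blowup}

Fix $R_1$ such that the graph of $g_0$ over $B'_{R_0}$ lies in $B_{R_1}$. For $\rho\ge2$ let $\eta_\rho$ equal $1$ in $B_{R_1}$, vanish outside $B_{\rho R_1}$, and equal $1-\log(|y|/R_1)/\log\rho$ in between. Suppose that $v$ vanishes on $\partial\Gamma\setminus B_{R_1}$. The Poincar\'e inequality on the spherical sections of $\Gamma$ bounds $\int v^2/|y|^2$ by $C\int|\nabla v|^2$ on $\Gamma_{\rho R_1}\setminus\Gamma_{R_1}$. Hence
\begin{equation}\label{e:cutoff}
\|\nabla(\eta_\rho v)\|_{L^2(\Gamma)}\le\Big(1+\frac C{\log\rho}\Big)\|\nabla v\|_{L^2(\Gamma_{\rho R_1})} .
\end{equation}
For $S\subset B'_{R_0}$ we introduce the seminorm
\[
n_\rho(S,f):=\sup\Big\{\int_\Gamma\nabla f\cdot\nabla v\,dy:\ v\in X(S),\ \supp v\subset\overline{B_{\rho R_1}},\ \|\nabla v\|_{L^2(\Gamma)}\le1\Big\}\le\|\nabla f\|_{L^2(\Gamma_{\rho R_1})} .
\]

\begin{lemma}\label{l:C}
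For $S_*\subset S\subset B'_{R_0}$ and $\psi\in\cP$ we have
\[
n_\rho(S,\psi)\le\cC(S,\psi)^{1/2}\le\Big(1+\frac C{\log\rho}\Big)n_\rho(S,\psi),\qquad c\|\psi\|^2_{L^2(\Gamma_1)}\le\cC(S,\psi)\le C\|\psi\|^2_{L^2(\Gamma_1)} .
\]
\end{lemma}

\begin{proof}
The number $\cC(S,\psi)^{1/2}$ is the norm of the functional $v\mapsto\int\nabla\psi\cdot\nabla v$ on $X(S)$. This functional vanishes on $(1-\eta_\rho)v$, so the first claim follows from \eqref{e:cutoff}. The upper bound in the second claim follows by taking $\rho=2$. If $\cC(S_*,\psi)=0$, the extension of $\psi$ by zero is harmonic across a piece of $\partial\Gamma$, so $\psi=0$. The lower bound follows, since $\cC(S,\psi)\ge\cC(S_*,\psi)$ and $\cP$ is finite dimensional.
\end{proof}

\begin{proposition}\label{p:blowup}
For $\e$ small and $\varphi\in E$ we have $\cT_{\Sigma_\e}(\varphi)\le C\e^{N-2}M_\varphi(4R_1\e)^2$. Moreover, uniformly for $\varphi\in E_\fin$,
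\[
\cT_{\Sigma_\e}(\varphi)=(1+o(1))\,\e^{N-2}\,\cC(S_\e,\Pi_\e\varphi)\ge c\,\e^{N-2}M_\varphi(\e)^2 .
\]
\end{proposition}

\begin{proof}
Fix $\rho$. We have $\cT_{\Sigma_\e}(\varphi)^{1/2}=\sup L_\varphi(f)/\|\nabla f\|$, over the Lipschitz functions $f$ supported in $\Omega\cup\Sigma_\e$. Given such an $f$, put $v(y)=\eta_\rho(y)f(F(\e y))$, which belongs to $X(S_\e)$. Since $L_\varphi$ vanishes on $H^1_0(\Omega)$,
\[
\e^{2-N}L_\varphi(f)=\int_\Gamma\big(A(\e y)\nabla u_\e\cdot\nabla v-\lambda\e^2u_\e v\big)\,dy=\int_\Gamma\nabla u_\e\cdot\nabla v\,dy+o(1)\|u_\e\|_{H^1(\Gamma_{\rho R_1})}\|\nabla v\|_{L^2(\Gamma)} .
\]
Here we used \eqref{e:scaled} and the bound $\|v\|_{L^2(\Gamma)}\le2\rho R_1\|\nabla v\|_{L^2(\Gamma)}$, obtained by integrating along vertical lines. By \eqref{e:cutoff},
\[
\|\nabla v\|_{L^2(\Gamma)}\le\big(1+C/\log\rho+o(1)\big)\,\e^{1-N/2}\|\nabla f\| .
\]
Conversely, each $v\in X(S_\e)$ supported in $\overline{B_{\rho R_1}}$ defines an admissible $f$ by $f(F(\e y))=v(y)$. The same expression for $L_\varphi(f)$ holds, and $\e^{1-N/2}\|\nabla f\|=(1+o(1))\|\nabla v\|_{L^2(\Gamma)}$. Thus
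\[
\big|\e^{1-N/2}\cT_{\Sigma_\e}(\varphi)^{1/2}-n_\rho(S_\e,u_\e)\big|\le\frac C{\log\rho}\,n_\rho(S_\e,u_\e)+o(1)\|u_\e\|_{H^1(\Gamma_{\rho R_1})} .
\]
Taking $\rho=2$ and using Lemma \ref{l:compact}(i) gives the first claim.

If $\varphi\in E_\fin$, Lemma \ref{l:uniform}(iii) allows us to replace $u_\e$ by $\Pi_\e\varphi$ with an error $o(M_\varphi(\e))$. It also gives $\|\Pi_\e\varphi\|_{L^2(\Gamma_1)}=(1+o(1))M_\varphi(\e)$. The second claim follows from Lemma \ref{l:C} by letting first $\e\to0$ and then $\rho\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{t:exponent} and \ref{t:main}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:exponent}]
By Theorem \ref{t:comparison} it suffices to consider $\tau_i=\tau_i(\Sigma_\e)$. Let $\gamma_i=k_j$. The space $E_{\ge j}$ has codimension at most $i-1$, and $E_{\le j}$ has dimension at least $i$. The min-max principle, Proposition \ref{p:blowup} and Lemma \ref{l:uniform} give
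\[
\tau_i\le C_\sigma\e^{N-2+2\sigma}\quad\text{for }\sigma<k_j,\qquad\tau_i\ge c_\sigma\e^{N-2+2\sigma}\quad\text{for }k_j<\sigma<\infty .
\]
This proves (ii) and the value of the exponent in (i).

Let $\gamma_i<\infty$, and let $\tau_i'$ be the $i$-th eigenvalue of $\cT_{\Sigma_\e}$ on $E_\fin$. By Proposition \ref{p:blowup}, $\tau_i'=(1+o(1))\e^{N-2}\mu_i^\e$. The numbers $\sqrt{\tau_i}$ are the singular values of the map $\varphi\mapsto\nabla w_\varphi$, whose norm on the orthogonal complement of $E_\fin$ is $O(\e^k)$ for every $k$. Hence $\sqrt{\tau_i}-\sqrt{\tau_i'}=O(\e^k)$ for every $k$, and $\tau_i=(1+o(1))\tau_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:dini}, $E=E_\fin$ and $\Psi$ is injective on each $E_j$. Since the degrees $k_j$ are distinct, $\Psi$ is injective on $E$. By Lemma \ref{l:C}, the forms $Q^\e(\varphi)=\cC(S_\e,\Psi\varphi)$ are then uniformly equivalent to $\|\varphi\|^2$. Let $D_\e$ act on $E_j$ as multiplication by $\e^{k_j}$. Proposition \ref{p:dini}, applied to a basis of each $E_j$, gives $\Pi_\e\varphi=\Psi D_\e\varphi+o(\|D_\e\varphi\|)$ uniformly on $E$. Thus
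\[
\cC(S_\e,\Pi_\e\varphi)=(1+o(1))\,Q^\e(D_\e\varphi).
\]
By Lemma \ref{l:graded}, $\mu_i^\e=(1+o(1))\cC_i(S_\e)\e^{2\gamma_i}$, with $\cC_i(S_\e)$ between two positive constants. We conclude by Theorem \ref{t:exponent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:V}]
The region $\e\cV\cap\partial\Omega$ has the form \eqref{e:family}, with $S_\e=\{x':(x',g(\e x')/\e)\in\cV\}$. Since $g(\e\,\cdot)/\e\to g_0$ locally uniformly, for small $\e$ the set $S_\e$ is contained in $S'$ and contains any given compact subset of $S$. The forms $\cC(\cdot,\psi)$ increase with the set. They converge along exhaustions of $S$, because the test functions have compact support. Both properties pass to the $\cC_i$, and the inequalities follow from Theorem \ref{t:main}.

If $g=g_0$ near $0$, then $S_\e=S$. If $\overline\cV\subset t\cV$, we can take $S'=tS$. Scaling gives $\cC(tS,\Psi\varphi)=t^{N-2}\cC(S,\Psi D_t\varphi)$, hence $\cC_i(tS)=t^{N+2\gamma_i-2}\cC_i(S)$, and we let $t\to1$.
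\end{proof}

\section{Proof of Theorem \ref{t:nondini}}\label{s:nondini}

Let $g(x')=\int_0^{|x'|}\omega_0(t)\,dt$. By concavity, $\nabla g$ has modulus of continuity $O(\omega_0)$. Let $\Omega\subset\{x_N>0\}$ be a bounded Lipschitz domain that coincides with $\{x_N>g(x')\}$ near $0$, and let $\varphi>0$ be its first eigenfunction, extended by zero.

The order of $\varphi$ is finite by Remark \ref{r:optimal}. Its blow-up limits are nonnegative, so Lemma \ref{l:order} shows that the order is $1$. Since $F(ry)/r\to y$, it also shows that
\begin{equation}\label{e:hopf}
\varphi(r\,\cdot)/M(r)\to c\,x_N^+\quad\text{in }L^2_\loc(\R^N),\qquad c>0 .
\end{equation}
Theorem \ref{t:exponent} gives $\lambda_1-\lambda_1(\Sigma_\e)=\e^{N+o(1)}$ and $\lambda_1-\lambda_1(\Sigma_\e)\le C\e^{N-2}M(\e)^2$. It remains to prove that $\liminf_{r\to0}M(r)/r=0$.

The distribution $\mu=\Delta\varphi+\lambda_1\varphi$ is a nonnegative measure on $\partial\Omega$. The function $\zeta_t=x_N\min\{t^{-N},|x|^{-N}\}$ is Lipschitz and superharmonic in $\{x_N>0\}$. Therefore
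\[
\int\zeta_t\,d\mu=\lambda_1\int\varphi\zeta_t\,dx-\int\nabla\varphi\cdot\nabla\zeta_t\,dx\le\lambda_1\int\varphi\,|x|^{1-N}dx<\infty .
\]
Letting $t\to0$ yields $\int x_N|x|^{-N}d\mu<\infty$.

Let $A_r=B_{2r}\setminus\overline{B_r}$. Testing $\mu$ with a rescaled cut-off function supported in $A_r$ and using \eqref{e:hopf}, we get $\mu(A_r)\ge c\,r^{N-2}M(r)$ for $r$ small. On $\partial\Omega\cap A_r$ we have $x_N\ge g(\frac r2e_1)\ge\frac r4\omega_0(r/4)$. Hence
\[
\sum_l\omega_0(2^{-l-2})\,2^lM(2^{-l})<\infty .
\]
Since $\sum_l\omega_0(2^{-l})=\infty$, this forces $\liminf_l2^lM(2^{-l})=0$. \qed

\section{Proof of Theorem \ref{t:flat}}\label{s:flat}

In this section $N\ge3$, and all functions are extended by zero outside their domains. We prove both statements at once by considering the Dirichlet problem for
\begin{equation}\label{e:weighted}
-\Delta\varphi=\lambda p\,\varphi,
\end{equation}
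where $p\equiv1$ for (i), and $p$ is the characteristic function of $\{x_N>1/2\}$ for (ii). The eigenvalues are the reciprocals of the positive eigenvalues of the compact operator on $H^1_0$ that represents $\int p\,uv$ in the Dirichlet product.

\subsection{Admissible domains}
Consider the box $(-L,L)\times(-1,1)^{N-2}\times(0,1)$, with $L>1$, and let $\alpha_1<\alpha_2<\alpha_3\le\cdots$ be the Dirichlet eigenvalues of its base. The eigenvalues of \eqref{e:weighted} in the box are the numbers $\Lambda_l(\alpha_j)$, where $\Lambda_l(\alpha)$ is the $l$-th Dirichlet eigenvalue of $-f''+\alpha f=\Lambda pf$ in $(0,1)$. Each $\Lambda_l$ is continuous and strictly increasing, and $\Lambda_1<\Lambda_2$. As $L\to\infty$, $\alpha_1$ and $\alpha_2$ have the same limit. So for $L$ large the second eigenvalue is $\Lambda_1(\alpha_2)$. It is simple, and its eigenfunction is odd in $x_1$.

By slightly rounding the edges, symmetrically in $x_1$, we obtain a smooth domain $\Omega_0$ with the same two properties, which coincides with $\{x_N>0\}$ near $0$. Its second eigenfunction $\varphi_0$ is the first eigenfunction of $\Omega_0\cap\{x_1>0\}$, so it has one sign there. The leading Taylor polynomial of $\varphi_0$ at $0$ is harmonic, is odd in $x_1$ and in $x_N$, and has one sign in $\{x_1>0,\,x_N>0\}$. It is therefore not orthogonal to $x_1x_N$ on the sphere, and so it is a nonzero multiple of $x_1x_N$.

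For a small $r_2>0$, let $\cG$ be the set of $2$-Lipschitz functions $g$ on $\R^{N-1}$ with $g(0)=0$ and $\supp g\subset\overline{B'_{r_2}}$. It is compact for uniform convergence. For $g\in\cG$, let $\Omega_g$ coincide with $\{x_N>g(x')\}$ in $B_{4r_2}$ and with $\Omega_0$ outside $B_{3r_2}$. We use the standard continuity of Dirichlet problems with respect to the domain \cite{Da}. If $r_2$ is small, the first three eigenvalues of $\Omega_g$ are close to those of $\Omega_0$, uniformly in $g\in\cG$. In particular the second one, $\lambda_g$, is simple and uniformly isolated. We choose its eigenfunction $\varphi_g$ close to $\varphi_0$, with $\|\nabla\varphi_g\|_{L^2(\R^N)}=1$. The map $g\mapsto\varphi_g\in H^1(\R^N)$ is continuous on $\cG$.

\subsection{A path of profiles}
For $s\in[1,2]$ let
\[
w_s(x')=a(s)|x_1|,\qquad a(s)=\cot\frac\pi{2s}\in[0,1],\qquad W_s=\{x_N>w_s(x')\}.
\]
Thus $W_s$ is a wedge of opening $\pi/s$, and $W_1$ is the half-space. A \emph{profile} is a pair $z=(s,P)$, where $P\ne0$ is harmonic in $W_s$, vanishes on $\partial W_s$, and is homogeneous of some degree $\gamma>0$. Profiles carry the topology of $[1,2]\times H^1_\loc(\R^N)$, for which the degree is continuous. We say that $g\in\cG$ \emph{realizes} $z$ if $g=w_s$ near $0$ and
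\[
r^{-\gamma}\varphi_g(r\,\cdot)\to cP\quad\text{in }H^1_\loc(\R^N)\text{ as }r\to0,\qquad\text{for some }c\ne0 .
\]

Let $(\varrho,\vartheta)$ be polar coordinates in the $(x_1,x_N)$-plane, with $\vartheta\in(0,\pi/s)$ measured from the face of $W_s$ on which $x_1>0$. For an integer $k\ge2$ set
\[
P_{k,s}=\varrho^{ks}\sin(ks\vartheta),\qquad Q_{k,s}=\varrho^s\sin(s\vartheta)\sum_{0\le j\le k/2}c_j\varrho^{2j}x_2^{k-2j},
\]
where $c_0=1$ and $4(j+1)(s+j+1)c_{j+1}=-(k-2j)(k-2j-1)c_j$. Both functions are harmonic in $W_s$ and vanish on its boundary. Their degrees are $ks$ and $s+k$. The variable $x_2$ is available because $N\ge3$. We have seen that $g=0$ realizes $(1,P_{2,1})=(1,2x_1x_N)$.

\begin{lemma}\label{l:path}
For every $k\ge2$ there is a continuous path of profiles from $(1,P_{k,1})$ to $(1,P_{k+1,1})$, along which the degree is at least $k$ and $a(s)\le\tan\frac\pi{2k}$.
\end{lemma}

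\begin{proof}
The degrees $ks$ and $s+k$ coincide at $s_k=k/(k-1)$, and $a(s_k)=\tan\frac\pi{2k}$. Consider the path
\[
(1,P_{k,1})\to(s_k,P_{k,s_k})\to(s_k,Q_{k,s_k})\to(1,Q_{k,1})\to(1,P_{k+1,1}).
\]
In the first and third legs we vary $s$. The second and fourth legs are segments between functions of equal degree. They avoid $0$, because each $Q_{k,s}$ depends on $x_2$ and no $P_{k,s}$ does.
\end{proof}

We shall show that every profile on this path can be realized, by modifying $g$ at smaller and smaller scales.

\subsection{A model problem}
Let $(s,P)$ be a profile, and let $G$ be a $2$-Lipschitz function with $G(0)=0$ and $G=w_s$ outside $B_3'$. Then $D_G=\{x_N>G(x')\}$ coincides with $W_s$ outside a compact subset of $B_7$. Fix $\xi\in C_c^\infty(B_8)$ with $\xi=1$ in $B_7$. There is a unique $U=U[G,P]\in H^1_\loc(\R^N)$ such that
\begin{equation}\label{e:model}
\Delta U=0\text{ in }D_G,\qquad U=0\text{ a.e. outside }D_G,\qquad U-P\in\mathcal D^{1,2}(\R^N).
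\end{equation}
Indeed, the elements of $\mathcal D^{1,2}(\R^N)$ that vanish outside $D_G$ form the closure $\mathcal D^{1,2}_0(D_G)$ of $C_c^\infty(D_G)$, as one sees by translating upwards. This gives uniqueness. Existence follows by solving for $U-(1-\xi)P$ in $\mathcal D^{1,2}_0(D_G)$, which also gives $\|\nabla(U-P)\|_{L^2(\R^N)}\le C\|P\|_{H^1(B_8)}$. By this bound and uniqueness, $U[G,P]$ depends continuously in $L^2_\loc$ on the profile and on $G$, for locally uniform convergence of $G$.

Now fix a profile $z_0=(s_0,P_0)$, and a number $\bar\gamma\notin\Deg W_{s_0}$ larger than its degree. Let $\mathcal Y_s\subset L^2(\Sp^{N-1})$ be spanned by the restrictions to the sphere of the profiles on $W_s$ of degree less than $\bar\gamma$. These are Dirichlet eigenfunctions of $W_s\cap\Sp^{N-1}$. Rescaling $\vartheta$ identifies these spherical domains by bi-Lipschitz maps whose distortion tends to $1$ as $s\to s_0$. Hence, for $s$ near $s_0$, the space $\mathcal Y_s$ has constant dimension $d$ and a basis $Y_1^s,\dots,Y_d^s$ that is continuous in $s$. We may assume that the $Y_j^{s_0}$ are orthonormal eigenfunctions, corresponding to degrees $d_j$. Define
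\[
J_s(v):=\Big(\int_{B_1}v(x)\,Y_j^s(x/|x|)\,dx\Big)_{j=1,\dots,d}\in\R^d .
\]
Fix $\chi\in C_c^\infty(B_2')$ with $\chi=1$ in $B_1'$, and let $O=\{x':2<|x'|<3,\ x_1>0\}$. Given profiles $z=(s,P)$ and $z'=(s',P')$, functions $h_1,\dots,h_d\in C_c^\infty(O)$ and $t\in\R^d$, we set
\[
G_t:=w_s+\chi\,(w_{s'}-w_s)+\sum_{i=1}^dt_ih_i .
\]
Thus $G_t=w_{s'}$ in $B_1'$ and $G_t=w_s$ outside $B_3'$.

\begin{lemma}\label{l:control}
Let $\eta\in(0,1/2]$. There are $h_1,\dots,h_d$, a number $t_0>0$ and a neighbourhood $\cU$ of $z_0$, consisting of profiles of degree less than $\bar\gamma$, such that for all $z,z'\in\cU$ and $|t|\le t_0$
\[
\Lip G_t\le a(s_0)+\eta,\qquad\big|J_{s'}(U[G_t,P])-J_{s'}(P')-t\big|\le t_0/2 .
\]
\end{lemma}

\begin{proof}
First let $z=z'=z_0$, and write $W=W_{s_0}$ and $Y_j=Y_j^{s_0}$. Let $\zeta_j\in\mathcal D^{1,2}_0(W)$ solve $-\Delta\zeta_j=Y_j(x/|x|)\mathbf 1_{B_1}$ in $W$. By separation of variables,
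\[
\zeta_j=\beta_j|x|^{2-N-d_j}Y_j(x/|x|)\quad\text{for }|x|>1,\qquad\text{with }\beta_j>0 .
\]
The perturbations $h_i$ act on a compact flat part of $\partial W$, away from the edge and from $\overline{B_1}$. Hadamard's formula therefore applies, see \cite{He}: pulling back to $W$ by a diffeomorphism supported near this part gives a coercive problem that depends smoothly on $t$. So $U[G_t,P_0]$ is differentiable in $t$ as an element of $L^2(B_1)$. Its derivative in $t_i$ at $t=0$ is the harmonic function of finite energy in $W$ with boundary values $-h_i\,\partial_{x_N}P_0$. By Green's formula,
\begin{equation}\label{e:hadamard}
\frac{\partial}{\partial t_i}\Big|_{t=0}J_{s_0}(U[G_t,P_0])_j=\int_{\partial W}h_i\;\partial_{x_N}P_0\;\partial_\nu\zeta_j\,dS .
\end{equation}

We claim that the $d$ functions $\partial_{x_N}P_0\,\partial_\nu\zeta_j$ are linearly independent on the part of $\partial W$ above $O$. By Schwarz reflection, $P_0$ and the $\zeta_j$ are analytic across this part. By uniqueness for the Cauchy problem, $\partial_{x_N}P_0$ vanishes on no open subset of it. So a vanishing linear combination gives a function $\sum_jb_j\zeta_j$ with zero Cauchy data there. This function vanishes in the connected set $W\setminus\overline{B_1}$, whence all $b_j=0$. This proves the claim.

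We can therefore choose the $h_i$ so that the matrix \eqref{e:hadamard} is the identity. Since $U[G_0,P_0]=P_0$, for $t_0$ small both inequalities hold when $z=z'=z_0$, with $\eta/2$ and $t_0/4$ in place of $\eta$ and $t_0/2$. By continuity and compactness of the ball $\{|t|\le t_0\}$, they hold as stated for $z,z'$ near $z_0$.
\end{proof}

\subsection{Passing from a profile to a nearby one}
To keep track of vanishing orders we use the norms
\[
\|f\|_\sigma:=\sup_{0<r\le1}r^{-\sigma}\|f(r\,\cdot)\|_{L^2(B_1)},
\]
which increase with $\sigma$. The function $\hat g$ in the next lemma will be used to smooth the edges of the wedges.

\begin{lemma}\label{l:step}
In the setting of Lemma \ref{l:control}, let $z,z'\in\cU$ have degrees $\gamma,\gamma'$, and let $g\in\cG$ realize $z$. Let $0<\sigma<\min\{\gamma,\gamma'\}$ and $\delta>0$. For every sufficiently small $\rho>0$ there is $\delta'>0$ with the following property. If $\hat g\in\cG$ equals $g$ in $B'_{4\rho}$ and $\|\hat g-g\|_{L^\infty}\le\delta'$, then for some $|t|\le t_0$ the function
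\begin{equation}\label{e:gtilde}
\tilde g_t(x'):=\begin{cases}\rho\,G_t(x'/\rho),&|x'|<3\rho,\\ \hat g(x'),&|x'|\ge3\rho,\end{cases}
\end{equation}
belongs to $\cG$, realizes $z'$, and satisfies $\|\varphi_{\tilde g_t}-\varphi_g\|_\sigma\le\delta$.
\end{lemma}

\begin{proof}
Let $\rho$ be so small that $g=w_s$ in $B'_{4\rho}$ and $4\rho<r_2$. Then $\tilde g_t\in\cG$ for $|t|\le t_0$. Let $c$ be the constant with which $g$ realizes $z$, and put
\[
\tilde\varphi_t=\varphi_{\tilde g_t},\qquad v_t=\frac{\tilde\varphi_t(\rho\,\cdot)}{c\rho^\gamma},\qquad e_\rho=\rho^{\gamma+N/2-1}.
\]
The constants below are independent of $\rho$ and $t$, and $\|\cdot\|_2$ is the norm of $L^2(\R^N)$. In Steps 1 and 2 we take $\hat g=g$.

\smallskip\noindent\emph{Step 1: energy estimate.} We claim that
\begin{equation}\label{e:energy}
\|\nabla(\tilde\varphi_t-\varphi_g)\|_2\le Ce_\rho .
\end{equation}
Since $g$ realizes $z$, we have $\|\nabla\varphi_g\|_{L^2(B_{8\rho})}+\rho^{-1}\|\varphi_g\|_{L^2(B_{8\rho})}\le Ce_\rho$. With $\xi_\rho=\xi(\cdot/\rho)$, the function $f=(1-\xi_\rho)\varphi_g$ lies in $H^1_0(\Omega_{\tilde g_t})$, and $\|\nabla(f-\varphi_g)\|_2\le Ce_\rho$. Let $q(u,\phi)=\int(\nabla u\cdot\nabla\phi-\lambda_gp\,u\phi)$. For $\phi\in H^1_0(\Omega_{\tilde g_t})$ we have $(1-\xi_\rho)\phi\in H^1_0(\Omega_g)$. Hence, using Hardy's inequality,
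\[
|q(f,\phi)|=|q(\varphi_g,\xi_\rho\phi)-q(\xi_\rho\varphi_g,\phi)|\le Ce_\rho\|\nabla\phi\|_2 .
\]
The eigenvalues of $\Omega_{\tilde g_t}$ other than the second stay at a fixed distance from $\lambda_g$. By the spectral theorem, $\|\nabla(f-b\tilde\varphi_t)\|_2\le Ce_\rho$ for some $b\in\R$. The normalizations give $b=1+O(e_\rho)$, and \eqref{e:energy} follows.

\smallskip\noindent\emph{Step 2: blow-up.} By \eqref{e:energy}, the difference $v_t-\varphi_g(\rho\,\cdot)/(c\rho^\gamma)$ is bounded in $\mathcal D^{1,2}(\R^N)$, and its second term tends to $P$. On any fixed ball and for $\rho$ small, $v_t$ vanishes outside $D_{G_t}$ and solves $-\Delta v_t=\rho^2\lambda_{\tilde g_t}p(0)v_t$ in $D_{G_t}$. So, if $\rho\to0$ and $t\to\bar t$, every limit of $v_t$ solves \eqref{e:model} with $G=G_{\bar t}$. By uniqueness, $v_t\to U[G_t,P]$ in $L^2(B_1)$, uniformly in $|t|\le t_0$.

\smallskip\noindent\emph{Step 3: choice of $t$.} By Step 2 and Lemma \ref{l:control}, for $\rho$ small we have
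\[
|J_{s'}(v_t)-J_{s'}(P')-t|\le\tfrac34t_0\quad\text{for all }|t|\le t_0 .
\]
Fix such a $\rho$. The map $g\mapsto\varphi_g$ is uniformly continuous on $\cG$. So there is $\delta'>0$ such that, for every $\hat g$ as in the statement, this inequality holds with $t_0$ on the right-hand side, and \eqref{e:energy} holds with $2C$ in place of $C$. The continuous map $t\mapsto t-J_{s'}(v_t)+J_{s'}(P')$ then sends the ball $\{|t|\le t_0\}$ into itself. By Brouwer's theorem there is $t$ in this ball with
\begin{equation}\label{e:match}
J_{s'}(v_t)=J_{s'}(P').
\end{equation}

\smallskip\noindent\emph{Step 4: the new profile.} In $W_{s'}\cap B_1$ we have $-\Delta v_t=\mu v_t$, with $\mu=\rho^2\lambda_{\tilde g_t}p(0)\in[0,1]$, and $v_t=0$ on $\partial W_{s'}$. Separation of variables gives
\[
v_t(x)=\sum_{\alpha\in\Deg W_{s'}}\phi_\alpha(|x|)\,H_\alpha(x),\qquad\phi_\alpha(r)=\sum_{j\ge0}\frac{(-\mu r^2/4)^j}{j!\,(\alpha+\frac N2)(\alpha+\frac N2+1)\cdots(\alpha+\frac N2+j-1)} .
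\]
Here $H_\alpha$ is harmonic, $\alpha$-homogeneous and zero on $\partial W_{s'}$, and $\frac34\le\phi_\alpha\le1$ on $[0,1]$. Since $\gamma'<\bar\gamma$, condition \eqref{e:match} implies that $H_\alpha=0$ for $\alpha<\gamma'$, and that $H_{\gamma'}$ is a positive multiple of $P'$. Hence $r^{-\gamma'}v_t(r\,\cdot)\to H_{\gamma'}$ in $L^2_\loc$, and in $H^1_\loc$ by Caccioppoli's inequality. So $\tilde g_t$ realizes $z'$. Moreover,
\begin{equation}\label{e:inner}
\|v_t(r\,\cdot)\|_{L^2(B_1)}\le\tfrac43r^{\gamma'}\|v_t\|_{L^2(B_1)}\le Cr^{\gamma'}\quad\text{for }r\le1 .
\end{equation}

\smallskip\noindent\emph{Step 5: the weighted norm.} If $r\ge\rho$, then \eqref{e:energy} and Hardy's inequality give
\[
\|(\tilde\varphi_t-\varphi_g)(r\,\cdot)\|_{L^2(B_1)}\le Cr^{1-N/2}e_\rho\le C\rho^\gamma\le C\rho^{\gamma-\sigma}r^\sigma .
\]
If $r\le\rho$, then by \eqref{e:inner} the same quantity is at most $C\rho^\gamma(r/\rho)^{\gamma'}+Cr^\gamma\le C\rho^{\gamma-\sigma}r^\sigma$. Thus $\|\tilde\varphi_t-\varphi_g\|_\sigma\le C\rho^{\gamma-\sigma}\le\delta$ for $\rho$ small.
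\end{proof}

\subsection{Iteration}

\begin{proposition}\label{p:stage}
Let $k\ge2$ and $0<r<r_2$. Let $g\in\cG$ be smooth, vanish in $B_r'$ and realize $(1,P_{k,1})$. Then there is $f\in C_c^\infty(B_r'\setminus\{0\})$ such that $g+f\in\cG$ realizes $(1,P_{k+1,1})$ and
\[
\|\nabla f\|_{L^\infty}\le\tan\frac\pi{2k}+\frac1k,\qquad\|\varphi_{g+f}-\varphi_g\|_{k-1}\le2^{-k}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:control} with $\eta=1/k$ at each point of the path of Lemma \ref{l:path}. By compactness there is a chain of profiles $z^0,\dots,z^l$ on the path, joining its endpoints, such that any two consecutive ones lie in one of the resulting neighbourhoods. Apply Lemma \ref{l:step} $l$ times along this chain, with no change outside the small ball (that is, with $\hat g$ equal to the current function), $\sigma=k-1$ and $\delta=2^{-k}/(l+1)$. We obtain $g+f^*\in\cG$ realizing $z^l=(1,P_{k+1,1})$. The function $f^*$ has compact support in $B_r'\setminus\{0\}$, and $\Lip f^*\le\tan\frac\pi{2k}+\frac1k$.

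Now apply Lemma \ref{l:step} once more, to $g+f^*$, with $z_0=z=z'=z^l$ and the same $\eta$, $\sigma$ and $\delta$. Choose $\rho$ so small that $f^*=0$ in $B'_{5\rho}$, and let $\hat g$ be the sum of $g$ and a sufficiently close mollification of $f^*$. Mollification does not increase the Lipschitz constant. In this last step $G_t=\sum_it_ih_i$ is smooth, has compact support in $O$, and satisfies $\Lip G_t\le1/k$. Hence the function \eqref{e:gtilde} has the form $g+f$, with $f$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flat}]
Start from $g^2=0$, and use Proposition \ref{p:stage} to define $g^{k+1}=g^k+f_k$ for $k\ge2$. We choose the radii so that the $f_k$ are supported in disjoint annuli shrinking to $0$. Then $g=\sum_kf_k\in\cG$ is smooth away from $0$. Since $\|\nabla f_k\|_{L^\infty}\to0$, it is of class $C^1$, with $\nabla g(0)=0$. Thus $\Omega=\Omega_g$ has the stated regularity, and its second eigenvalue is simple.

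Since $g^k\to g$ uniformly, $\varphi_{g^k}\to\varphi_g$ in $H^1(\R^N)$. The function $\varphi_{g^k}$ vanishes to order $k$ at $0$, so
\[
\|\varphi_g\|_{k-1}\le\|\varphi_{g^k}\|_{k-1}+\sum_{j\ge k}\|\varphi_{g^{j+1}}-\varphi_{g^j}\|_{j-1}<\infty\quad\text{for every }k\ge2 .
\]
The local boundedness estimate for the subsolution $|\varphi_g|$ gives $\varphi_g(x)=O(|x|^k)$ for every $k$.

For $p\equiv1$ this proves (i); the statement on $\lambda_2(\Sigma_\e)$ follows from Theorem \ref{t:exponent}(ii). For the other weight, $\varphi_g$ is harmonic in $\Omega\cap B_{1/2}$ and vanishes continuously on $\partial\Omega$. It is not identically zero in $\Omega\cap B_{1/2}$, by interior unique continuation for \eqref{e:weighted}. This proves (ii).
\end{proof}

\appendix
\section{A lemma on quadratic forms}

\begin{lemma}\label{l:graded}
Let $E=E_1\oplus\dots\oplus E_\ell$ be an orthogonal decomposition of a Euclidean space, let $k_1<\dots<k_\ell$ be real numbers, and let $D_\e$ act on $E_j$ as multiplication by $\e^{k_j}$. Let $Q^\e$ be quadratic forms with $c\|\cdot\|^2\le Q^\e\le C\|\cdot\|^2$, and set
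\[
Q_j^\e(\varphi)=\min_{\chi\in E_1\oplus\dots\oplus E_{j-1}}Q^\e(\varphi+\chi),\qquad\varphi\in E_j .
\]
Then the eigenvalues of $Q_j^\e$ lie in $[c,C]$. As $\e\to0$, the eigenvalues of $Q^\e(D_\e\,\cdot)$ are, up to factors $1+o(1)$, those of the forms $\e^{2k_j}Q_j^\e$, $j=1,\dots,\ell$.
\end{lemma}

\begin{proof}
The first claim follows from $\|\varphi+\chi\|\ge\|\varphi\|$ and from the choice $\chi=0$. For $\varphi\in E_j$ let $R_\e\varphi$ be the minimizing $\chi$, and extend $R_\e$ linearly to $E$. These maps are uniformly bounded. For $\varphi\in E_j$, the vector $\varphi+R_\e\varphi$ is $Q^\e$-orthogonal to $E_1\oplus\dots\oplus E_{j-1}$. Hence the spaces $(I+R_\e)E_j$ are mutually $Q^\e$-orthogonal. Put $T_\e=I+D_\e^{-1}R_\e D_\e$. For $\varphi=\sum_j\varphi_j$ with $\varphi_j\in E_j$ we get
\[
Q^\e(D_\e T_\e\varphi)=Q^\e\big((I+R_\e)D_\e\varphi\big)=\sum_j\e^{2k_j}Q_j^\e(\varphi_j).
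\]
The map $D_\e^{-1}R_\e D_\e$ vanishes on $E_1$ and is $O(\e^{k_j-k_{j-1}})$ on $E_j$ for $j\geq2$. So $T_\e\to I$, and the min-max principle gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFL} L. Abatangelo, V. Felli and C. L\'ena, Eigenvalue variation under moving mixed Dirichlet--Neumann boundary conditions and applications, \emph{ESAIM Control Optim. Calc. Var.} 26 (2020).

\bibitem{ALM} L. Abatangelo, C. L\'ena and P. Musolino, Ramification of multiple eigenvalues for the Dirichlet-Laplacian in perforated domains, \emph{J. Funct. Anal.} 283 (2022), 109718. Corrigendum, arXiv:2606.03996.

\bibitem{AO} L. Abatangelo and R. Ognibene, Sharp behavior of Dirichlet--Laplacian eigenvalues for a class of singularly perturbed problems, arXiv:2301.11729.

\bibitem{AE} V. Adolfsson and L. Escauriaza, $C^{1,\alpha}$ domains and unique continuation at the boundary, \emph{Comm. Pure Appl. Math.} 50 (1997).

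\bibitem{AEK} V. Adolfsson, L. Escauriaza and C. Kenig, Convex domains and unique continuation at the boundary, \emph{Rev. Mat. Iberoamericana} 11 (1995).

\bibitem{Al} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, \emph{J. Math. Anal. Appl.} 386 (2012).

\bibitem{AN} D. E. Apushkinskaya and A. I. Nazarov, A counterexample to the Hopf--Oleinik lemma (elliptic case), \emph{Anal. PDE} 9 (2016).

\bibitem{BORS} A. Bisterzo, R. Ognibene, P. Roychowdhury and G. Siclari, On the stability of eigenvalues of varying bilinear forms in abstract Hilbertian settings and applications, arXiv:2608.16788.

\bibitem{BS} A. Bisterzo and G. Siclari, Quantitative spectral stability for compact operators, arXiv:2407.20809.

\bibitem{BDV} E. Bonnetier, C. Dapogny and M. S. Vogelius, Small perturbations in the type of boundary conditions for an elliptic operator, arXiv:2106.07407.

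\bibitem{Da} D. Daners, Dirichlet problems on varying domains, \emph{J. Differential Equations} 188 (2003).

\bibitem{FNO} V. Felli, B. Noris and R. Ognibene, Eigenvalues of the Laplacian with moving mixed boundary conditions: the case of disappearing Neumann region, \emph{J. Differential Equations} 320 (2022).

\bibitem{Ga} R. R. Gadyl'shin, Ramification of a multiple eigenvalue of the Dirichlet problem for the Laplacian under singular perturbation of the boundary condition, \emph{Math. Notes} 52 (1992).

\bibitem{HW} A. H\"anel and T. Weidl, Spectral asymptotics for the Dirichlet Laplacian with a Neumann window via a Birman--Schwinger analysis of the Dirichlet-to-Neumann operator, arXiv:1511.05529.

\bibitem{He} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge University Press, 2005.

\bibitem{KZ} C. Kenig and Z. Zhao, Expansion of harmonic functions near the boundary of Dini domains, arXiv:2107.06324.

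\bibitem{KL} D. Kriventsov and Z. Li, Asymptotic expansions for harmonic functions at conical boundary points, arXiv:2307.10517.

\bibitem{KN} I. Kukavica and K. Nystr\"om, Unique continuation on the boundary for Dini domains, \emph{Proc. Amer. Math. Soc.} 126 (1998).

\bibitem{LS} F. Lin and Z. Shen, Nodal sets and doubling conditions in elliptic homogenization, \emph{Acta Math. Sin. (Engl. Ser.)} 35 (2019).

\bibitem{LMNN} A. Logunov, E. Malinnikova, N. Nadirashvili and F. Nazarov, The sharp upper bound for the area of the nodal sets of Dirichlet Laplace eigenfunctions, \emph{Geom. Funct. Anal.} 31 (2021); arXiv:2104.09012.

\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, \emph{Arch. Rational Mech. Anal.} 54 (1974).

\bibitem{Pl} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys.} 11 (1963).

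\bibitem{To} X. Tolsa, Unique continuation at the boundary for harmonic functions in $C^1$ domains and Lipschitz domains with small constant, \emph{Comm. Pure Appl. Math.} 76 (2023); arXiv:2004.10721.

\end{thebibliography}

\end{document}
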